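\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\HH}{\mathrm H}
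\newcommand{\h}{\mathsf h}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\md}{\text{-mod}}

\begin{document}

\title[Quantum doubles of Nichols algebras]{Koszulity and cohomology of quantum doubles of Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum double of a finite Nichols algebra in any complex braided fusion category has a Koszul category of modules. Its cohomology ring is a finitely generated normal domain, concentrated in even degrees, with rational singularities.

We deduce the Etingof--Ostrik finite generation conjecture for every complex finite tensor category which is Morita equivalent to one with the Chevalley property.
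\end{abstract}

\maketitle

\section{Introduction}

Small quantum groups have very regular homological behaviour. At a root of unity of large enough odd order, their regular blocks are Koszul \cite{AJS}, and their cohomology vanishes in odd degrees and is the coordinate ring of the nilpotent cone \cite{GK}; see \cite{BNPP} for small orders. Etingof and Ostrik conjectured that one part of this picture, the finite generation of cohomology, holds for every finite tensor category \cite{EO}.

Quantum doubles of finite-dimensional Nichols algebras form a much larger family. They are still quasitriangular, and Angiono and Yamane showed that in diagonal type their $R$-matrices have the familiar product form \cite{AY}. In general, however, there is no Lie algebra or nilpotent cone behind them. Finite generation has been obtained through explicit presentations, for pointed Hopf algebras over abelian groups \cite{MPSW,AAPW} and for the Fomin--Kirillov algebra of dimension $12$ \cite{SV}. Over an arbitrary semisimple Hopf algebra or fusion category, neither a classification nor presentations are available.

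\medskip

We show that the homological picture holds in this generality. For every finite Nichols algebra in a braided fusion category, the category of modules over the quantum double is Koszul (Theorem \ref{thm:koszul}). Every Koszul braided finite tensor category satisfies the Etingof--Ostrik conjecture, and its cohomology ring is an evenly graded normal domain with rational singularities (Theorem \ref{thm:cohomology}). The $R$-matrix is essential for the second result: it forces a polynomial identity on the Ext algebra, modulo nilpotent ideals.

Because odd cohomology vanishes, finite generation survives deformation. We obtain the conjecture for all finite tensor categories with the Chevalley property, for all categories Morita equivalent to them, and for their centers (Theorem \ref{thm:chevalley}). It also follows that a finite-dimensional Hopf algebra whose coradical is any Hopf subalgebra is a cocycle deformation of a bosonized Nichols algebra (Corollary \ref{coro:hopf}). This is the outcome expected from the lifting method \cite{AS}; see \cite{An,AG} for abelian groups and \cite{AHV} for groups of odd order. No classification result is used. We do not settle the conjecture for arbitrary finite tensor categories.

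\medskip

The proof of Koszulity follows the weight method of \cite{BGS}. It uses factorizable sheaves, introduced for small quantum groups in \cite{BFS} and for braided bialgebras in \cite{KS}, where a version for Yetter-Drinfeld modules is proposed. Arithmetic aspects and weights of these sheaves are studied in \cite{SW,Ma}. We also use Godfard's Hodge structures on conformal blocks, from the preprint \cite{Go}. This input is not needed when the fusion category is unitary.

In Section \ref{sec:prelim} we collect the results that we use. In Section \ref{sec:koszul} we construct the projective modules of the double as nearby cycles and prove Koszulity. Section \ref{sec:cohomology} is purely algebraic and treats Koszul braided categories. Section \ref{sec:chevalley} contains the applications.

\subsection*{Notation}
We work over $\C$. In a finite tensor category $\cA$, $X^\vee$ is the dual of $X$ and $\dim X$ is its Frobenius-Perron dimension. Projective and injective objects coincide and form a tensor ideal \cite{EO}. The ring $\HH(\cA)=\Ext^*_\cA(\one,\one)$ is graded commutative. We say that $\cA$
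\begin{itemize}
\item has \emph{finitely generated cohomology} if $\HH(\cA)$ is a finitely generated algebra and each $\Ext^*_\cA(\one,X)$ is a finitely generated module over it;
\item has the \emph{Chevalley property} if tensor products of simple objects are semisimple;
\item is \emph{Koszul} if, as an abelian category, it is the category of finite-dimensional modules over a finite-dimensional Koszul algebra.
\end{itemize}
The Drinfeld center of $\cA$ is $\cZ(\cA)$. A graded object is \emph{finite} if almost all its components vanish.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum doubles of Nichols algebras}\label{subsec:doubles}

Let $\cC$ be a braided fusion category and $V\in\cC$ an object whose Nichols algebra $B=\cB(V)$ is finite. The left Yetter-Drinfeld modules over $B$ in $\cC$ form a braided finite tensor category $\cD(V)$, see \cite{Be}. If $\cC=\cZ(\cA_0)$ for a fusion category $\cA_0$, and $B\md$ is the tensor category of $B$-modules in $\cA_0$, then
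\begin{equation}\label{eq:center}
\cZ(B\md)\simeq\cD(V).
\end{equation}
Indeed, a half-braiding amounts to its restriction to the trivial modules together with a coaction, read off from its value on $B$. In particular, if $V$ is a Yetter-Drinfeld module over a semisimple Hopf algebra $K$, then $\cD(V)$ is the category of modules over the quantum double of $B\#K$.

We also consider $\Z$-graded objects of $\cD(V)$, with shifts $X\langle k\rangle_n=X_{n-k}$, and write $\hom$ for morphisms of degree zero. They are the graded modules over a finite-dimensional $\Z$-graded algebra whose module category is $\cD(V)$. So simple and projective objects admit gradings, and $\Hom(X,Y)=\bigoplus_k\hom(X\langle k\rangle,Y)$.

The forgetful functor to $B$-modules has an exact right adjoint. The one to $B$-comodules has an exact left adjoint $\operatorname{Ind}=B\ot-$. For $U\in\cC$, placed in degree $0$ with trivial coaction, $M(U)=\operatorname{Ind}U$ is the \emph{Verma module}. If $U$ is simple then $M(U)$ has a unique simple quotient $L(U)$, and every simple object is of this form.

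Let $T_j(X)$ be the homology of the bar complex of the module $X$, and $T^j(X)$ the cohomology of the cobar complex of the comodule $X$. These are graded objects of $\cC$. Thus $T_0(X)=X/B^+X$, and $T^0(X)$ is the object of coinvariants. For $X=L(U)$ both equal $U$, in degree $0$. The next lemma is a form of the identification of tilting and projective modules in \cite{BT}.

\begin{lemma}\label{lem:tilting}
A graded object $X\in\cD(V)$ is projective if and only if $T_j(X)=T^j(X)=0$ for all $j>0$. In this case $X$ has a filtration with subquotients $M(T_0(X)_n)\langle n\rangle$, and for each graded projective $Y$,
\begin{equation}\label{eq:dimhom}
\dim\hom(X,Y)=\sum_n\dim\Hom_\cC\big(T_0(X)_n,T^0(Y)_n\big).
\end{equation}
\end{lemma}

\begin{proof}
The vanishing means that $X$ is a free module and a cofree comodule. Projective objects have both properties, because the two adjoints are exact. If $X$ is a free module, the subobjects $B\cdot X_{\le n}$ give the filtration. If $X$ is also cofree, then it is a projective comodule. Hence $X\ot X^\vee\ot X$ is filtered by projective objects $M(U)\ot X^\vee\ot X\simeq\operatorname{Ind}(U\ot X^\vee\ot X)$, and its direct summand $X$ is projective. Finally \eqref{eq:dimhom} follows by applying the exact functor $\hom(-,Y)$ to the filtration.
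\end{proof}

\subsection{Bialgebras and factorizable sheaves}

Let $\Sym^n$ be the space of effective divisors of degree $n$ on $\C$, stratified by multiplicities. Let $\cV$ be a semisimple braided monoidal category with finitely many simple objects, not necessarily rigid. A perverse sheaf with values in $\cV$ is a family of ordinary perverse sheaves indexed by the simple objects.

A \emph{factorizable sheaf} is a sequence of such perverse sheaves $\cF_n$ on $\Sym^n$, constructible for this stratification, with $\cF_0=\one$, together with isomorphisms
$$\cF_{n_1+\dots+n_m}\simeq\cF_{n_1}\boxtimes\dots\boxtimes\cF_{n_m}$$
over the divisors having $n_i$ points in the $i$-th of $m$ disjoint discs. The isomorphisms are associative and vary continuously with the discs, the tensor product being transported by the braiding.

\begin{theorem}\cite[\S3.3]{KS}\label{thm:KS}
There is an equivalence $R\mapsto(\cL_n(R))_{n\ge0}$ from connected graded bialgebras $R=\bigoplus_{n\ge0}R_n$, $R_n\in\cV$, to factorizable sheaves. It is compatible with duality. The stalk of $\cL_n(R)$ at $n\cdot0$ is the degree $n$ part of the reduced bar complex of $R$, and dually the costalk is that of the cobar complex. \qed
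\end{theorem}

We need one feature of the construction \cite[\S4.2]{KS}. The sheaf $\cL_n(R)$ is an explicit complex of cellular sheaves, with stalk at $\sum n_iz_i$ the tensor product of the degree $n_i$ parts of the bar complex. All its maps are built from the product, the coproduct and the braiding. The degree of a component of $R$ serves only as the multiplicity of the point which carries it.

\subsection{Hodge modules and conformal blocks}\label{subsec:hodge}

By a \emph{Hodge module} we mean an algebraic mixed Hodge module with real coefficients \cite{Sa} endowed with an action of $\C$. It has an underlying complex perverse sheaf. Over a point we get complex mixed Hodge structures, which we call \emph{Hodge structures}; there is a line of each type $(p,q)\in\Z^2$. We also allow formal twists by lines of type $(p,-p)$, $p\in\mathbb Q$, which have weight $0$. Deligne's bigrading gives each Hodge structure a \emph{weight grading}, which is functorial and compatible with tensor products. We use three standard facts.

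\begin{enumerate}
\item[(H1)] For Hodge modules $\cF,\cG$, the space of morphisms of the underlying perverse sheaves is a Hodge structure, namely $H^0R\Gamma R\mathcal Hom(\cF,\cG)$. A linear map into it from a Hodge structure $N$ is a morphism if and only if $N\ot\cF\to\cG$ is a morphism of Hodge modules. Hence composition respects these structures, and so does any functor on Hodge modules which lifts a functor on perverse sheaves and commutes with $N\ot-$.
\item[(H2)] Let $\cF$ be pure of weight $0$ on $\C^n$ and constructible for a stratification invariant under a contracting $\C^\times$-action, and let $i$ be the inclusion of the origin. Then $H^ji^*\cF$ and $H^ji^!\cF$ are pure of weight $j$. Indeed $i^*\cF=R\Gamma(\cF)$ and $i^!\cF=R\Gamma_c(\cF)$, which gives both weight estimates.
\item[(H3)] Let $g$ be a function and $j$ the inclusion of $\{g\ne0\}$. The unipotent nearby cycles $\psi^u_g\cF$ are the kernel of $j_!(\cF\ot g^*J_k)\to j_*(\cF\ot g^*J_k)$ for $k\gg0$, where $J_1\subset J_2\subset\cdots$ are the standard unipotent variations on $\C^\times$ \cite{Bei}.
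\end{enumerate}
Nearby cycles are always normalized so as to preserve perversity.

For simple objects $Y,Y_1,\dots,Y_n$ of $\cC$, the spaces $\Hom_\cC(Y,Y_1\ot\dots\ot Y_n)$ form a local system on the configuration space of $n$ points in $\C$. There is an integer $r\geq1$ such that the $r$-th power of every double braiding in $\cC$ is the identity. These local systems therefore extend to the compactification by stable $r$-twisted curves, on which the equations of the boundary divisors acquire $r$-th roots.

\begin{theorem}\cite{Go}\label{thm:godfard}
The extended local systems carry polarizable complex variations of Hodge structure, with rational Hodge indices, for which the permutation isomorphisms and the gluing isomorphisms along the boundary are isomorphisms of variations. \qed
\end{theorem}

Replacing each type $(p,q)$ by $(p,-p)$, we assume that all these variations have weight $0$. If $\cC$ is unitary, one can simply take them of type $(0,0)$. The external product of $\cC$-valued Hodge modules is formed with the resulting Hodge structures on the spaces $\Hom_\cC(Y,Y_1\ot Y_2)$.

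\subsection{Koszul categories and periodic complexes}\label{subsec:periodic}

Let $\cD$ be a Koszul finite tensor category, $S$ the direct sum of its simple objects, and $E=\Ext^*_\cD(S,S)$. By \cite{BGS}, $E$ is generated by $E_0$ and $E_1$, and the Koszul complex is a finite resolution of $E_0$ by finitely generated projective $E$-modules. So $E$ has finite global dimension. Also $R\End(S)$ is formal, since its internal and cohomological degrees agree on cohomology.

Let $\cK$ be the homotopy category of $\Z/2$-graded complexes of injective ind-objects of $\cD$. We write $\Hom^*$ for morphisms of both parities. Taking an injective resolution and summing its even and its odd terms gives a functor $D^b(\cD)\to\cK$, which we omit from the notation. The following facts are usually stated for $\Z$-graded complexes, and the proofs are the same here.

\begin{enumerate}
\item[(K1)] $\cK$ is a monoidal triangulated category, $\ot$ preserves coproducts, and $D^b(\cD)\to\cK$ is monoidal. The object $S$ is a compact generator with $\End^*(S)=E$ \cite{Kr,BK}.
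\item[(K2)] By formality and \cite{Ke}, $\cK$ is equivalent to the derived category of $\Z/2$-graded right dg $E$-modules. The dg module corresponding to $Q$ has cohomology $\h(Q)=\Hom^*(S,Q)$.
\item[(K3)] Every $Q\in\cK$ is isomorphic to a \emph{minimal} complex, that is, one whose differential vanishes on the socle \cite[Appendix B]{Kr}. This socle is $\h(Q)$.
\end{enumerate}
In particular the module $E_0$ corresponds to the injective hull of $S$, which is a projective generator of $\cD$. Therefore
\begin{equation}\label{eq:exact}
Q\text{ is an exact complex}\iff\Hom^*(E_0,Q)=0.
\end{equation}

\section{Koszulity of quantum doubles}\label{sec:koszul}

In this section $\cC$, $V$ and $B$ are as in Subsection \ref{subsec:doubles}. We put a Hodge structure on the endomorphism algebra of a projective generator of $\cD(V)$, and show that its weight grading is Koszul.

\subsection{Yetter-Drinfeld modules as factorizable sheaves}

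Let $\cV=\cC\oplus\cC\varepsilon$, with the tensor product and braiding of $\cC$ and the rule $\varepsilon^2=0$. Let $X=\bigoplus_{n\ge0}X_n$, $X_n\in\cC$, be a graded Yetter-Drinfeld module over $B$, possibly not finite. Then $X\ot B$ is a Hopf bimodule, and this gives an equivalence with graded Hopf bimodules \cite{BD}. The axioms of a Hopf bimodule say exactly that
$$R_X=B\oplus(X\ot B)\varepsilon$$
is a bialgebra in $\cV$. We grade $R_X$ by putting $B_n$ in degree $2n$ and $X_n$ in degree $2n+1$.

By Theorem \ref{thm:KS} and factorization, the $\varepsilon^0$-part of $\cL(R_X)$ is supported on the divisors $2D$, and the $\varepsilon$-part on the divisors $x+2D$. The maps $D\mapsto 2D$ and $(x,D)\mapsto x+2D$ are finite and injective. So we obtain $\cC$-valued perverse sheaves
$$\cI_n\ \text{ on }\Sym^n,\qquad \cF_n(X)\ \text{ on }\Sym^n_*:=\C\times\Sym^n,$$
where $\cI$ does not depend on $X$. The factorization isomorphisms have the form $\cF_{a+b}\simeq\cF_a\boxtimes\cI_b$, with the marked point $x$ in the first disc. We call a sequence $(\cF_n)$ with this structure a \emph{factorizable module}.

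These sheaves are constant along translations of $\C$. We write $\cF_n^\circ=\cF_n|_{x=0}[-1]$, a perverse sheaf on $\Sym^n$ which determines $\cF_n$, and $i$ for the inclusion of $n\cdot0$.

\begin{prop}\label{prop:equivalence}
The functor $X\mapsto(\cF_n(X))$ is an equivalence between nonnegatively graded Yetter-Drinfeld modules and factorizable modules. Moreover:
\begin{enumerate}
\item[(i)] $H^{-j}i^*\cF^\circ_n(X)\simeq T_j(X)_n$ and $H^ji^!\cF^\circ_n(X)\simeq T^j(X)_n$.
\item[(ii)] The shift $\langle1\rangle$ corresponds to the direct image under $(x,D)\mapsto(x,D+x)$.
\item[(iii)] $\cI_n$ and $\cF_n(L(U))$ are the intersection complexes of the local systems $V^{\ot n}$ and $U\ot V^{\ot n}$ given by the braiding, up to the sign character.
\end{enumerate}
\end{prop}

\begin{proof}
We restrict Theorem \ref{thm:KS} to bialgebras with $\varepsilon^0$-part $B$ and $\varepsilon$-part in odd degrees, and to morphisms which are the identity on $B$. This gives the equivalence.

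The $\varepsilon$-part of the bar complex of $R_X$ is the two-sided bar complex of $X\ot B$, shifted by one. As $X\ot B$ is a free right module, it computes $T_*(X)$. This and the dual argument give (i).

The bialgebras $R_X$ and $R_{X\langle1\rangle}$ differ only in that the degrees of the $\varepsilon$-part are raised by $2$. So (ii) follows from the description after Theorem \ref{thm:KS}.

For (iii), consider a point $(x,\,n_0x+\sum_{k=1}^mn_kz_k)$ of a stratum of dimension $m+1$. By factorization and (i), the stalk of $\cF_n(L(U))$ in degree $-m-1$ is $T_0(L(U))_{n_0}\ot\bigotimes_k(B^+/(B^+)^2)_{n_k}$. It vanishes unless $n_0=0$ and all $n_k=1$, that is, unless the stratum is open. The same holds for the costalk in degree $m+1$, since $T^0(L(U))=U$ and the primitives of $B$ are $V$. These conditions characterize the intersection complex. The proof for $\cI_n$ is the same.
\end{proof}

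We need an algebraic form of the factorization isomorphisms. Let $r$ be as in Subsection \ref{subsec:hodge}. For $t\ne0$ let $D'_t$ be the translate of a divisor $D'$ by $t^{-r}$. Let $W\subset\Sym^a_*\times\Sym^b\times\C$ be the Zariski open set of those $(x,D,D',t)$ such that $t=0$ or $D'_t$ is disjoint from $x+D$. The map $\pi(x,D,D',t)=(x,D+D'_t)$ is smooth on $W\cap\{t\ne0\}$. So
$$\spe(\cF)=\psi_t(\pi^*\cF[1])$$
is an exact functor from perverse sheaves on $\Sym^{a+b}_*$ to perverse sheaves on $\Sym^a_*\times\Sym^b$, and likewise for Hodge modules.

For a factorizable module, $\pi^*\cF_{a+b}$ is the pull-back of $\cF_a\boxtimes\cI_b$ near each point of $\{t=0\}$, because the monodromy in $t$ is the $r$-th power of a double braiding. We obtain isomorphisms
$$\mu_{a,b}:\spe(\cF_{a+b})\xrightarrow{\ \sim\ }\cF_a\boxtimes\cI_b .$$
By continuity and associativity, compatibility with factorization can be tested on two distant discs. Hence a sequence $f_n:\cF_n\to\cF'_n$ is a morphism of factorizable modules if and only if
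\begin{equation}\label{eq:morphism}
\mu_{a,b}\circ\spe(f_{a+b})=(f_a\boxtimes\id)\circ\mu_{a,b}\qquad\text{for all }a,b.
\end{equation}

\subsection{Projective objects as nearby cycles}

Fix a simple $U\in\cC$. Let $\cM_n$ be the extension by zero of the restriction of $\cF_n(L(U))$ to $\{x\notin D\}$. Add a second point $y\in\C$, $y\ne x$. Let $\cG_n$ be the $*$-extension of the restriction of $\cM_n\boxtimes\C[1]$ to $\{y\notin D\}$. Both open sets are complements of hypersurfaces, so $\cM_n$ and $\cG_n$ are perverse. Set
$$\cP_n=\psi^u_{y-x}(\cG_n).$$
These operations affect only the disc containing $x$, and they commute with $-\boxtimes\cI_b$. So $(\cM_n)$ and $(\cP_n)$ inherit factorization isomorphisms. They are constant along translations, hence by factorization locally constant along the strata. Thus they are factorizable modules.

By Proposition \ref{prop:equivalence}(i), $(\cM_n)$ corresponds to a module which is free on $U$ in degree $0$, that is, to $M(U)$. Let $P(U)$ be the module corresponding to $(\cP_n)$.

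\begin{prop}\label{prop:projective}
$P(U)$ is finite, and the sum $P$ of the $P(U)$ over all simple $U$ is a projective generator of $\cD(V)$.
\end{prop}

\begin{proof}
On $\{x=0\}$ the sheaf $\cG_n$ is constructible for a stratification invariant under dilations of $(y,D)$. So its Milnor fibre at the origin can be replaced by the whole fibre $\{y=1\}$. Let $\cG^1_n$ be the perverse restriction of $\cG_n$ to that fibre. Then $i^*\cP^\circ_n$ is a direct summand of $R\Gamma(\Sym^n,\cG_n^1)$. By duality, $i^!\cP_n^\circ$ is a direct summand of $R\Gamma_c(\Sym^n,\cG_n^1)$.

We claim that both complexes are concentrated in degree $0$. In $\Sym^n(\PP^1)=\PP^n$, let $H_p$ be the hyperplane of divisors containing $p$. On the complement of $H_0\cup H_1\cup H_\infty$, each component of $\cG_n^1$ is the intersection complex of a local system $\Hom_\cC(Y,U\ot V^{\ot n})$. Near a divisor $\sum n_p\,p$, the space $\PP^n$ is a product of symmetric powers of small discs. There the local system is a direct sum of external products. To see this, decompose the tensor product of the objects in each finite disc into simple objects $Y_1,\dots,Y_m$. The finite discs then carry the multiplicity spaces, and the disc at infinity carries $\Hom_\cC(Y,Y_1\ot\dots\ot Y_m\ot V^{\ot n_\infty})$.

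Consequently the $!$- and $*$-extensions across $H_0$, $H_1$, $H_\infty$ can be taken in any order. Each of our two complexes is the cohomology of a perverse sheaf on $\PP^n$ which is a $!$-extension across $H_0$ and a $*$-extension across $H_1$; they differ only along $H_\infty$. So each is the cohomology of a perverse sheaf on $\PP^n\setminus H_1$, and also the compactly supported cohomology of one on $\PP^n\setminus H_0$. Both spaces are affine, and Artin vanishing proves the claim. Hence
$$T_j(P(U))=T^j(P(U))=0\qquad\text{for }j>0.$$

Next we compute the dimension $c_n$ of $H^0(\Sym^n,\cG^1_n)$. It equals the Euler characteristic of the restriction of $\cG_n^1$ to $\Sym^n(\C\setminus\{0,1\})$. The stalk at $\sum n_kz_k$ has Euler characteristic $\dim U\prod_kp_{n_k}$, where, by the bar complex, $p(s)=\sum p_ns^n$ is the inverse of $\sum(\dim B_n)s^n$. Summing over the strata,
$$\sum_nc_ns^n=\dim U\cdot p(s)^{\chi(\C\setminus\{0,1\})}=\dim U\cdot\sum_n(\dim B_n)s^n .$$
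This is a polynomial. So $T_0(P(U))$ is finite, and then so is $P(U)$. By Lemma \ref{lem:tilting} it is projective.

The subobjects of $\cM_n\boxtimes\C[1]$ are pulled back from $\Sym^n_*$, so no nonzero one is supported on $\{y\in D\}$. Thus $\cM_n\boxtimes\C[1]\to\cG_n$ is injective. Applying $\psi^u_{y-x}$ gives $M(U)\subseteq P(U)$. Every simple object embeds in a projective object, hence in a Verma module by Lemma \ref{lem:tilting}, hence in $P$. So every indecomposable injective object is a summand of $P$.
\end{proof}

\subsection{Weights}

By Theorem \ref{thm:godfard}, the local systems $V^{\ot n}$ and $U\ot V^{\ot n}$ are variations of weight $0$. We twist them by the $n$-th power of the line of type $(-1,0)$. By Proposition \ref{prop:equivalence}(iii), $\cI_n$ and $\cF_n(L(U))$ become pure Hodge modules, and $\cF_n^\circ(L(U))$ has weight $0$.

\begin{definition}
A \emph{Hodge object} is a nonnegatively graded $X\in\cD(V)$, with a structure of Hodge module on each $\cF_n(X)$, such that all $\mu_{a,b}$ are isomorphisms of Hodge modules.
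\end{definition}

Hodge objects form an abelian category, since $\spe$ and $-\boxtimes\cI_b$ are exact. They can be tensored with Hodge structures. By Proposition \ref{prop:equivalence}(ii) they can be shifted by $\langle1\rangle$; we invert this shift formally, so that negative degrees are allowed.

\begin{lemma}\label{lem:lift}
$L(U)$ and $P(U)$ are Hodge objects.
\end{lemma}

\begin{proof}
Over reduced configurations, the family $(x,D+D'_t)$ extends to $t=0$ as a family of $r$-twisted curves, in which the two clusters lie on different components. By Theorem \ref{thm:godfard}, $\mu_{a,b}$ is an isomorphism of variations for $L(U)$ on the open stratum. Both of its sides are pure intersection complexes, since the monodromy in $t$ is trivial. So it is an isomorphism of Hodge modules.

By (H3), $\cP_n$ is obtained from $\cF_n(L(U))$ by the following steps: adding the parameter $y$; tensoring with variations in $y-x$; taking kernels; and restricting to, and $!$- or $*$-extending from, the sets $\{x\notin D\}$, $\{y\notin D\}$, $\{y\ne x\}$. All of them are defined for Hodge modules. Each preserves the condition on the $\mu_{a,b}$, with $y$ as a parameter. This is clear except for the extensions. After an extension, both sides of $\mu_{a,b}$ are $!$-extensions, or both are $*$-extensions, as perverse sheaves. They are then such extensions as Hodge modules, and the condition can be checked on the open set.
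\end{proof}

Let $X,Y$ be Hodge objects. By (H1), the sequences $(f_n)_{n\le N}$ satisfying \eqref{eq:morphism} for $a+b\le N$ form a Hodge structure. The inverse limit over $N$ is the finite-dimensional space $\hom(X,Y)$, which is therefore a Hodge structure. Composition and shift respect these structures, and the evaluation $\hom(X,Y)\ot X\to Y$ is a morphism of Hodge objects.

\begin{lemma}\label{lem:filtration}
Let $X,Y$ be nonnegatively graded Hodge objects which are projective in $\cD(V)$. Then $\hom(X,Y)$ has a natural finite filtration by Hodge substructures, with subquotients
$$\Hom_\cC\big(H^0i^*\cF^\circ_n(X),\,H^0i^!\cF_n^\circ(Y)\big),\qquad n\ge0.$$
\end{lemma}

\begin{proof}
Let $F^n$ consist of the $f$ with $f_m=0$ for all $m<n$. If $f\in F^n$, then $f_n^\circ$ vanishes away from the origin, by factorization. So it factors through a unique map $H^0i^*\cF^\circ_n(X)\to H^0i^!\cF^\circ_n(Y)$. This embeds $F^n/F^{n+1}$ in the stated Hodge structure. By \eqref{eq:dimhom} and Proposition \ref{prop:equivalence}(i), all these embeddings are bijective.
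\end{proof}

\begin{theorem}\label{thm:koszul}
Let $V$ be an object of a braided fusion category such that $\cB(V)$ is finite. Then $\cD(V)$ is Koszul.
\end{theorem}

\begin{proof}
We endow $\mathbf A=\End(P)=\bigoplus_k\hom(P\langle k\rangle,P)$ with its weight grading. The functor $\Hom(P,-)$ identifies $\cD(V)$ with right $\mathbf A$-modules. It takes Hodge objects to graded modules, and it preserves the gradings of the spaces of morphisms.

For each Hodge object $X$, Proposition \ref{prop:projective} gives morphisms of Hodge objects
$$\bigoplus_k\hom(P\langle k\rangle,X)\ot P\langle k\rangle\twoheadrightarrow X\hookrightarrow\bigoplus_k\hom(X,P\langle k\rangle)^*\ot P\langle k\rangle .$$
Let $L,L'$ be shifts of $L(U),L(U')$. Iterating, we get a projective resolution $Q_\bullet\to L$ and an injective resolution $L'\to I^\bullet$ by Hodge objects. The double complex $\hom(Q_\bullet,I^\bullet)$ computes the extensions of $L$ by $L'$ of degree zero, with their weight grading.

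Fix $j$. Only finitely many terms matter for the $j$-th cohomology, so after a shift we may assume that they are nonnegatively graded. The stalks and costalks at the origin of projective objects lie in degree $0$. Hence the complexes $H^0i^*\cF^\circ_n(Q_\bullet)$ and $H^0i^!\cF^\circ_n(I^\bullet)$ compute $i^*\cF^\circ_n(L)$ and $i^!\cF^\circ_n(L')$. So Lemma \ref{lem:filtration} filters the double complex, and the $n$-th subquotient has $j$-th cohomology
$$\bigoplus_{a+b=j}\Hom_\cC\big(H^{-a}i^*\cF_n^\circ(L),\,H^bi^!\cF_n^\circ(L')\big).$$
By (H2) this is pure of weight $j$. Summing over all shifts, we see that $\Ext^j_{\mathbf A}(L(U),L(U'))$ is concentrated in degree $j$.

Let $A$ be the endomorphism algebra of the sum of the graded projective covers of the $L(U)$. It is a graded basic algebra, Morita equivalent to $\mathbf A$. The case $j=1$ shows that $A$ is generated by its semisimple part, in degree $0$, and by elements of degree $-1$. Reversing the sign of the grading, the statement for all $j$ says that $A$ is Koszul \cite[Proposition 2.1.3]{BGS}.
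\end{proof}

\section{Cohomology of Koszul braided tensor categories}\label{sec:cohomology}

In this section $\cD$ is any Koszul braided finite tensor category. We keep the notation of Subsection \ref{subsec:periodic} and set $\HH=\HH(\cD)$, $\m=E_{>0}$. Let $e\in E_0$ be the idempotent of $\one$, so $eEe=\HH$. The even part $\HH^{\ev}$ embeds in the center of $E$ by $\zeta\mapsto\zeta\ot\id_S$. Our aim is to show that $E$ is finite over it.

\subsection{A polynomial identity}

The next argument adapts the use of symmetric groups in \cite{De}. Although $\cD$ is only braided, the braid group acts by permutations on tensor products of morphisms with source $\one$.

\begin{lemma}\label{lem:PI}
Let $\ell>(\dim S)^2$ and let $a_1,\dots,a_\ell\in E$ be homogeneous of even degrees. Then $s=\sum_{\sigma\in\mathbb S_\ell}\operatorname{sgn}(\sigma)\,a_{\sigma(1)}\cdots a_{\sigma(\ell)}$ generates a nilpotent ideal of $E$.
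\end{lemma}

\begin{proof}
Let $Y=S\ot S^\vee$ and identify $E$ with $\Ext^*(\one,Y)$. Products in $E$ are tensor products followed by the multiplication of the algebra $Y$, up to signs in odd degrees. Define
$$\tau:(\C^\ell)^{\ot n}\to\Ext^*(\one,Y^{\ot n}),\qquad v_{i_1}\ot\dots\ot v_{i_n}\mapsto a_{i_1}\ot\dots\ot a_{i_n},$$
where $(v_i)$ is the standard basis. By naturality of the braiding, $\tau$ is equivariant for the braid group, which acts on the source through $\mathbb S_n$. On the target it acts through $\End(Y^{\ot n})$, whose dimension is at most $(\dim Y)^{2n}$. So each irreducible $\mathbb S_n$-module in the image of $\tau$ has dimension at most $(\dim Y)^n$.

Let $\omega=v_1\wedge\dots\wedge v_\ell$ and $n=m\ell$. By Schur-Weyl duality, $\omega^{\ot m}$ lies in the isotypic component of the partition $(m^\ell)$. The corresponding irreducible module has dimension $n!\prod_{i=0}^{\ell-1}i!/(m+i)!$, whose $n$-th root tends to $\ell>\dim Y$ as $m\to\infty$. Hence $\tau(\omega^{\ot m})=0$ for some $m$, and so $s^{\ot m}=0$. Using the braiding again, any tensor product containing $m$ factors $s$ vanishes. Thus $(EsE)^m=0$.
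\end{proof}

\subsection{Finite-dimensional modules over the Ext algebra}

Here modules are $\Z/2$-graded right $E$-modules. We call a module \emph{torsion} if a power of $\m$ annihilates it. For a module $N$ and for $Q\in\cK$, set
$$H^p_\m(N)=\varinjlim_n\Ext^p_E(E/\m^n,N),\qquad\gamma(Q)=\varinjlim_n\Hom^*(E/\m^n,Q).$$
The functor $\gamma$ is homological and has a natural map to $\h$. By \eqref{eq:exact} it vanishes on exact complexes.

\begin{lemma}\label{lem:local}
\emph{(i)} If $N$ is torsion, then $H^p_\m(N)=0$ for $p>0$.

\emph{(ii)} If $H^p_\m(\h(Q))=0$ for all $p>0$, then $\gamma(Q)$ maps isomorphically onto $H^0_\m(\h(Q))$.
\end{lemma}

\begin{proof}
The modules $E/\m^n$ have resolutions of uniformly bounded length by finitely generated $\Z$-graded projective modules. So in (i) we may assume $N=E_0$. For $p>0$, the space $\Ext^p_E(E/\m^n,E_0)$ lives in internal degrees $\le-n$. The transition maps preserve this degree, so the limit is zero. The same resolutions give a spectral sequence $H^p_\m(\h(Q))\Rightarrow\gamma(Q)$ with finitely many columns, which proves (ii).
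\end{proof}

The following proposition is the key step. Its proof uses tensor idempotents in the sense of Rickard \cite{Ri}.

\begin{prop}\label{prop:orthogonal}
Let $N$ be a finite-dimensional simple module which is not torsion. Then the corresponding complex $Q\in\cK$ is exact. Equivalently, $\Ext^*_E(E_0,N)=0$.
\end{prop}

\begin{proof}
By (K3) we may take $Q$ with terms in $\cD$, so $\End^*(Q\ot S^\vee)$ is finite-dimensional. Therefore the $\Z/2$-graded ideal $I=\{b\in E:\id_Q\ot b^\vee=0\}$ has finite codimension. For any $F\in\cK$, it annihilates
$$\h(F\ot Q)=\Hom^*(\one,F\ot Q\ot S^\vee).$$
Let $\bar E=E/I$, with radical $J$, and let $\bar\m$ be the image of $\m$. The ideal $(\bar\m+J)/J$ of $\bar E/J$ has an identity element. Lift it to an even idempotent $\bar a\in\bar\m$, and lift $\bar a$ to an even element $a\in\m$. Then $\bar\m\subseteq\bar E\bar a\bar E+J$. Hence
\begin{equation}\label{eq:fitting}
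\text{an $\bar E$-module on which $1-a$ is invertible is torsion.}
\end{equation}

Let $C\in\cK$ be the cone of $1-a:S\to S$. It is compact. It is also an exact complex, because $a$ is a sum of classes of positive degree and so acts by zero on the cohomology of the complex $S$. Bousfield localization at the compact objects $C\ot X$, $X\in\cD$, gives a triangle
$$G\to\one\to F\to G[1].$$
Here $G$ lies in the localizing subcategory generated by these objects, so $G$ is exact, and $\Hom^*(C\ot X,F)=0$ for all $X\in\cD$. The objects $Z$ with $\Hom^*(C,F\ot Z)=0$ form a localizing subcategory. It contains $S$, by duality, so it contains $Q$. Thus $1-a$ is invertible on $\h(F\ot Q)$, and this module is torsion by \eqref{eq:fitting}.

The complex $G\ot Q$ is exact, since $\ot$ is biexact. So $\gamma(Q)\simeq\gamma(F\ot Q)$, and $\gamma(F\ot Q)\simeq\h(F\ot Q)$ by Lemma \ref{lem:local}. The composite isomorphism factors through $\h(Q)=N$. Therefore the torsion module $\h(F\ot Q)$ is a quotient of $N$, and it must vanish. So $F\ot Q=0$, and $Q\simeq G\ot Q$ is exact.
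\end{proof}

\begin{prop}\label{prop:detect}
A finite-dimensional module annihilated by $\HH^{\ev}_{>0}$ is torsion.
\end{prop}

\begin{proof}
Otherwise there is such a module $N$ which is simple and not torsion. Let $Q$ be the corresponding minimal complex. For $\zeta\in\HH^{\ev}_{>0}$, the endomorphism $\zeta\ot\id_Q$ vanishes on the socle $N$ of $Q$, so it is nilpotent. Hence $\zeta$ acts nilpotently on the finite-dimensional module $N_1=\h(Q\ot S^\vee)$. Note that $N_1e=\Hom^*(\one,Q\ot S^\vee)\simeq N\ne0$.

We claim that no composition factor of $N_1$ is torsion. By the vanishing of $\Ext^1$ in Proposition \ref{prop:orthogonal}, there is a torsion submodule $T\subseteq N_1$ such that $N_1/T$ has no torsion composition factor. The same proposition gives $H^*_\m(N_1/T)=0$. So $\gamma(Q\ot S^\vee)\simeq T$ by Lemma \ref{lem:local}. But $Q$ is exact, hence so is $Q\ot S^\vee$, and $T=0$.

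Choose a composition factor $N_2$ of $N_1$ and a homogeneous vector $0\ne v\in N_2e$. Then $v\m=N_2\m=N_2$, so $v\in v\,e\m e$. By parity, $v=v\zeta$ for some $\zeta\in\HH^{\ev}_{>0}$. This contradicts the nilpotency of $\zeta$ on $N_1$.
\end{proof}

\subsection{The cohomology ring}

\begin{theorem}\label{thm:cohomology}
Let $\cD$ be a Koszul braided finite tensor category.
\begin{enumerate}
\item[(i)] $\cD$ has finitely generated cohomology.
\item[(ii)] The block $E'$ of $E$ containing $e$ is a prime ring with center $\HH(\cD)$.
\item[(iii)] $\HH(\cD)$ is concentrated in even degrees and is a normal domain with rational singularities. Its Krull dimension is $d$, where $d+1$ is the Loewy length of the projective cover of $\one$.
\end{enumerate}
In particular these statements hold for the categories $\cD(V)$ of Theorem \ref{thm:koszul}.
\end{theorem}

\begin{proof}
(i) Let $\mathfrak n$ be the sum of the nilpotent homogeneous ideals of $E$, and let $\bar E=E/(\mathfrak n+\HH^{\ev}_{>0}E)$. By Lemma \ref{lem:PI}, the finitely generated algebra $\bar E^{\ev}$ satisfies a polynomial identity. So its Jacobson radical is nilpotent and its simple modules are finite-dimensional \cite[\S6.3]{Ro}.

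Suppose that $\bar E$ is infinite-dimensional. Then $\bar E^{\ev}_{>0}$ is not nilpotent, so it acts nontrivially on a simple $\bar E^{\ev}$-module $N$. The odd part of $\bar E$ is generated by $\bar E_1$ over $\bar E^{\ev}$. Thus $N\ot_{\bar E^{\ev}}\bar E$ is finite-dimensional and not torsion, contrary to Proposition \ref{prop:detect}.

Hence some $E_n$, $n>0$, lies in the sum of $\HH^{\ev}_{>0}E$ and a nilpotent ideal. Then $E_{nm}=(E_n)^m\subseteq\HH^{\ev}_{>0}E$ for some $m$. So $E$ is a finite $\HH^{\ev}$-module, and $\HH^{\ev}$ is finitely generated by the Artin-Tate lemma. Now (i) follows by induction on the length of objects.

(ii), (iii) In a block of a self-injective graded algebra generated in degrees $0$ and $1$, all indecomposable projective modules have the same Loewy length \cite{MV}. So, by the Koszul complex, each simple summand $N$ of $E'_0$ has projective dimension $d$, and $E'$ has global dimension $d$. Under (K2), $N$ corresponds to an indecomposable projective object $Q$. Thus $\bigoplus_p\Ext^p_E(N,E)=\Hom_\cD(Q,S)$ is one-dimensional, and it must sit in degree $p=d$. It follows that $H^p_\m(E')=0$ for $p\ne d$.

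Let $O\subseteq\HH^{\ev}$ be a homogeneous Noether normalization. As $E'$ is a finite $O$-algebra, $H^*_\m(E')$ is also its local cohomology over $O$. So $E'$ is a Cohen-Macaulay $O$-module of dimension $d$. It is faithful, so $O$ has dimension $d$ and $E'$ is free over $O$. Any simple $E'$-module, graded or not, is finite-dimensional. It has projective dimension $d$ over $O$, hence at least $d$ over $E'$, hence exactly $d$.

This says that $E'$ is homologically homogeneous. Such a ring is a finite product of prime rings with normal centers \cite{BH}. Being indecomposable, $E'$ is prime. Then $\HH=eE'e$ is prime and graded commutative, so it is a domain without odd elements. The map $z\mapsto ze$ from the center of $E'$ to $\HH$ is injective because $E'$ is prime, and surjective because $\HH=\HH^{\ev}$. Finally, in characteristic zero, the center of a prime homologically homogeneous affine algebra which is finite over its center has rational singularities \cite[Theorem 1.1]{SVdB}.
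\end{proof}

\section{Tensor categories with the Chevalley property}\label{sec:chevalley}

\subsection{Finite pre-Nichols algebras}

The absence of nilpotent classes shows that all the relations of a Nichols algebra are needed for finiteness.

\begin{prop}\label{prop:prenichols}
Let $R$ be a finite connected graded Hopf algebra in a braided fusion category, generated by $V=R_1$. Then $R=\cB(V)$.
\end{prop}

\begin{proof}
Let $I$ be the kernel of $R\to B=\cB(V)$, and suppose that $I\ne0$. With the regular action and the coadjoint coaction, we have an exact sequence in $\cD(V)$,
$$0\to I/IR^+\to R^+/IR^+\to B\to\one\to0 .$$
Pushing out to a simple quotient $L$ of $I/IR^+$ gives $\xi\in\Ext^2(\one,L)$. Since $I\subseteq(R^+)^2$, the resulting extension of $B^+$ by $L$ does not split over $B$. As $B$ is a projective $B$-module, $\xi\ne0$. By Theorem \ref{thm:cohomology}(ii) there is $\eta\in\Ext^*(L,\one)$ with $\eta\xi\ne0$. By (iii), $\eta^{\ot n}\xi^{\ot n}=(\eta\xi)^n\ne0$. So $\xi^{\ot n}\ne0$ for all $n$.

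On the other hand, $\bigoplus_nI^n/I^{n+1}$ is the bosonization by $B$ of a finite connected graded Hopf algebra in $\cD(V)$, with degree one part $I/IR^+$, see \cite{BD}. The $n$-th quantum symmetrizer of $I/IR^+$ factors through the degree $n$ part of that Hopf algebra. So it vanishes for $n\gg0$, and so does the one of the quotient $L$. But the braid group fixes $\xi^{\ot n}$, because $\xi$ has even degree and source $\one$. Thus $n!\,\xi^{\ot n}=0$, a contradiction.
\end{proof}

\subsection{Finite generation}

Let $\cA$ be a finite tensor category with the Chevalley property, and $\cA_0$ the fusion category of its semisimple objects. Write $\cA=\Lambda\md$ with $\Lambda$ basic, filter $\Lambda$ by the powers of its radical $J$, and set $\gr\cA=(\gr\Lambda)\md$.

\begin{lemma}\label{lem:degeneration}
\emph{(i)} $\gr\cA$ is a finite tensor category, equivalent to $\cB(V)\md$ for some $V\in\cZ(\cA_0)$ with $\cB(V)$ finite.

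\emph{(ii)} There is a finite-dimensional augmented algebra $\mathbf D$, with a finite $\Z$-filtration, such that $\cZ(\cA)\simeq\mathbf D\md$ and $\cZ(\gr\cA)\simeq(\gr\mathbf D)\md$. In both cases $\one$ is the trivial module.
\end{lemma}

\begin{proof}
(i) The tensor product of $\cA$ has the form $T\ot_{\Lambda\ot_\C\Lambda}(X\ot_\C Y)$, for a bimodule $T$ which is projective on the right. Filter $T$ by its radical series as a right module. The Chevalley property says that $J$ raises this filtration.

By a filtered object we mean an object of $\cA$ with a finite decreasing filtration with semisimple subquotients. Filtered objects are closed under tensor products and duals, and
$$\gr(X\ot Y)=\gr T\ot_{\gr\Lambda\ot_\C\gr\Lambda}(\gr X\ot_\C\gr Y).$$
So $\gr T$, with the associated graded constraints, defines a biexact tensor product on $\gr\cA$ for which $\gr$ is monoidal. In particular the projective objects of $\gr\cA$ are rigid. By biexactness so are all cokernels of maps between them, that is, all objects.

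Restriction to $\Lambda/J\subseteq\gr\Lambda$ is a tensor functor $\gr\cA\to\cA_0$, left inverse to the inclusion. So the Hopf monad $\gr\Lambda\ot_{\Lambda/J}-$ on $\cA_0$ is augmented. By \cite[\S5]{BLV}, it is $R\ot-$ for a Hopf algebra $R\in\cZ(\cA_0)$. Like the monad, $R$ is finite, connected graded and generated in degree one. Now apply Proposition \ref{prop:prenichols}.

(ii) The center is the category of modules over the right exact monad $\mathsf Z(X)=\int^YY^\vee\ot X\ot Y$ \cite{BV}, hence over the algebra $\mathbf D=\mathsf Z(\Lambda)$. The object $\mathsf Z(X)$ is the quotient of $\Lambda^\vee\ot X\ot\Lambda$ by the dinaturality relations. For filtered $X$ we give it the quotient filtration.

Each filtered object $Y$ is a strict quotient, and by duality a strict subobject, of a sum of projective objects with shifted radical filtrations. So by dinaturality the structure map $Y^\vee\ot X\ot Y\to\mathsf Z(X)$ is filtered. The unit and the product of $\mathsf Z$ are given by these maps, and its action on $\one$ by evaluation, so they are filtered. We obtain a surjection of augmented algebras $\mathbf D'\to\gr\mathbf D$, where $\mathbf D'$ is the algebra attached in the same way to $\gr\cA$.

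The class of $\mathsf Z(X)$ in the Grothendieck ring is $\sum_{k,l}c_{kl}[L_k^\vee][X][L_l]$, where the $L_k$ are the simple objects and $(c_{kl})$ is the Cartan matrix. The ring and the matrix are the same for $\cA$ and $\gr\cA$. So $\mathbf D'$ and $\mathbf D$ have the same dimension, and $\mathbf D'\simeq\gr\mathbf D$.
\end{proof}

\begin{theorem}\label{thm:chevalley}
Let $\cA'$ be a finite tensor category which is Morita equivalent to a finite tensor category $\cA$ with the Chevalley property. Then $\cA'$ and $\cZ(\cA')$ have finitely generated cohomology, and $\HH(\cZ(\cA'))$ is a domain concentrated in even degrees.
\end{theorem}

\begin{proof}
We have $\cZ(\cA')\simeq\cZ(\cA)$ \cite{EO}. By Lemma \ref{lem:degeneration} and \eqref{eq:center}, the cobar complex of $\mathbf D$ gives a multiplicative spectral sequence from $\HH(\cD(V))$ to $\HH(\cZ(\cA))$. The filtration is finite in each degree. The first term is concentrated in even degrees by Theorem \ref{thm:cohomology}, so all differentials vanish. Hence $\gr\HH(\cZ(\cA))\simeq\HH(\cD(V))$, and $\HH(\cZ(\cA))$ is a finitely generated domain in even degrees.

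For a $\mathbf D$-module $X$ we argue as in \cite{FS}. Choose a compatible finite filtration on $X$. Then there is a spectral sequence of $\HH(\cD(V))$-modules from $\Ext^*_{\gr\mathbf D}(\one,\gr X)$ to $\Ext^*_{\mathbf D}(\one,X)$. Its first term is a Noetherian module, so its limit is finitely generated. Thus $\cZ(\cA')$ has finitely generated cohomology.

The last step is that of \cite{NP}. The forgetful functor $\cZ(\cA')\to\cA'$ has an exact right adjoint $I$. So $\Ext^*_{\cA'}(\one,X)=\Ext^*_{\cZ(\cA')}(\one,IX)$ is finite over $\HH(\cZ(\cA'))$, which acts through $\HH(\cA')$. The case $X=\one$ shows that $\HH(\cA')$ is a finitely generated algebra.
\end{proof}

\subsection{Further consequences for Hopf algebras}

\begin{coro}\label{coro:hopf}
Let $H$ be a finite-dimensional Hopf algebra whose coradical $K$ is a Hopf subalgebra. Then $H$, $H^*$ and the quantum double of $H$ have finitely generated cohomology. Moreover $\gr H\simeq\cB(V)\#K$ for a Yetter-Drinfeld module $V$ over $K$, and $H$ is a cocycle deformation of $\gr H$.
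\end{coro}

\begin{proof}
The category of $H$-comodules has the Chevalley property and is Morita equivalent to that of $H$-modules. So Theorem \ref{thm:chevalley} gives the first claim. Write $A=\gr H=R\#K$ for the coradical filtration. The graded dual of $R$ is generated in degree one, so it is a Nichols algebra by Proposition \ref{prop:prenichols}. Then so is $R$.

Consider the normalized Gerstenhaber-Schack bicomplex \cite{GS}, with terms $C^{p,q}\subseteq\Hom(A^{\ot p},A^{\ot q})$ for $p,q\ge0$. Its cohomology is that of $A$ in the category of Hopf bimodules \cite{Ta}, namely $\HH(\cD(V))$. So it vanishes in degree $3$.

Identify $H$ with $A$ as a filtered vector space, respecting unit and counit. Regard $H$ as a coquasi-bialgebra structure on $A$ whose associator, product and coproduct differ from those of $A$ by maps lowering the degree by at least $k$; initially $k=1$. By the axioms, the differences of degree $-k$ form a $3$-cocycle in $C^{3,0}\oplus C^{2,1}\oplus C^{1,2}$. It is the coboundary of a cochain of degree $-k$. Since $C^{0,2}\subseteq A\ot A$ has no negative degrees, this cochain is a pair $(\sigma,\varphi)\in C^{2,0}\oplus C^{1,1}$. With suitable signs, the gauge transformation $\epsilon\ot\epsilon\pm\sigma$ and the change of coordinates $\id\pm\varphi$ remove the terms of degree $-k$.

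After finitely many steps we reach $A$. The composite gauge transformation relates two trivial associators, so it is a Hopf $2$-cocycle.
\end{proof}

\begin{example}
Let $\chi$ be a bicharacter with finite-dimensional Nichols algebra, realized over a finite abelian group $\Gamma$, and let $\mathfrak u(\chi)$ be the quantum double of \cite[\S4.2]{AY}. By Theorems \ref{thm:koszul} and \ref{thm:cohomology}, every block of $\mathfrak u(\chi)$ is Morita equivalent to a Koszul algebra, and $H^*(\mathfrak u(\chi),\C)$ is the coordinate ring of an irreducible normal cone with rational singularities. There is no restriction on the type of $\chi$ or on the orders of the roots of unity.

Passing to the double is necessary. Let $\zeta$ be a primitive cube root of unity, $\Gamma=(\Z/3)^3$ and
$$(q_{ij})=\begin{pmatrix}\zeta&1&\zeta^2\\1&\zeta&\zeta^2\\ \zeta&\zeta&\zeta\end{pmatrix}.$$
Then $\cB(V)$ is a quantum linear space with the minimal relations $x_i^3=0$, so the basic algebra $\cB(V)\#\C\Gamma$ is not Koszul. Each row of the matrix has product $1$. So the product of the three classes dual to the $x_i$ is a nonzero $\Gamma$-invariant class, and $H^3(\cB(V)\#\C\Gamma,\C)\ne0$, whereas $H^3(\mathfrak u(\chi),\C)=0$.
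\end{example}

\end{document}
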